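\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\S{\mathbb S}
\def\p{\partial}
\def\g{\gamma}
\def\e{\epsilon}
\def\E{\mathcal E}
\def\M{\mathcal M}
\def\H{\mathcal H}
\def\F{\mathcal F}
\def\tX{\widetilde X}
\def\tx{\tilde x}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\title{The local ray transform on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The local injectivity theorems of Uhlmann--Vasy and Zhou for the X-ray transform require dimension at least three. We treat smooth surfaces. Near a strictly convex boundary point we prove injectivity and logarithmic stability for geodesic flows, magnetic flows, and all flows whose geodesic curvature has degree at most two in the direction. As a consequence, the geodesic X-ray transform is injective, and solenoidally injective on tensors, on every compact non-trapping surface with strictly convex boundary. We also show that local injectivity can fail for a general smooth flow on a surface.
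\end{abstract}
\maketitle

\section{Introduction}

Let $(\tX,g)$ be a smooth Riemannian surface and $X\subset\tX$ a domain with smooth boundary. We integrate functions over the unit speed solutions of
\[
\nabla_{\g'}\g'=E(\g,\g'),
\]
where $E(z,v)\perp v$ is smooth on $S\tX$. In the terminology of \cite{Z}, these curves are the \emph{$\E$-geodesics} and $If(\g)=\int f(\g(t))\,dt$ is the \emph{$\E$-geodesic transform}. We write $G$ for the generator of the flow on $S\tX$.

A function on $S\tX$ has \emph{degree at most $m$} if it is a trigonometric polynomial of degree at most $m$ on each fibre. Locally $E=\lambda v^\perp$ with $\lambda$ scalar, and $\deg E$ denotes the degree of $\lambda$. Geodesic and magnetic flows have $\deg E\le0$, and Gaussian thermostats have $\deg E\le1$.

If $d\phi(q)\ne0$, the set $\{\phi\ge\phi(q)\}$ is \emph{strictly $\E$-convex} at $q$ when $G^2\phi(q,v)<0$ for all $v$ with $G\phi(q,v)=0$. For $\overline X=\{\rho\ge0\}$, with $\rho$ a boundary defining function, this is the condition used in \cite{Z}. Given a relatively open $O\subset\overline X$, let $\M_O$ be the set of $\E$-geodesic segments in $O$ with both ends on $\p X$. It carries the measure $|\langle v,\nu\rangle|\,ds\,d\theta$ on initial vectors, where $\nu$ is the unit normal. The local problem is:

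\emph{Does $If|_{\M_O}$ determine $f$ in $O$?}

Suppose $\overline X$ is strictly $\E$-convex at $p\in\p X$. As in \cite{UV,Z}, work in a chart around $p$, fix a small $\e_0>0$, and put
\[
\tx=-\rho-\e_0|z-p|^2,\qquad O_p=\{\tx>-c\}\cap\overline X .
\]
In dimension $n\ge3$ the answer for $O=O_p$ is yes, by \cite{UV} for geodesics and by \cite{Z} for every $E$. Our main theorem is the two-dimensional statement.

\begin{Theorem}\label{main}
Let $\dim\tX=2$ and $\deg E\le2$, and let $\overline X$ be strictly $\E$-convex at $p\in\p X$. For small $c>0$ the map $f\mapsto If|_{\M_{O_p}}$ is injective on $L^2(O_p)$.

Moreover, $p$ has a neighborhood $O'$ in $\overline X$ with the following property. For each $s>0$ there are $C,\sigma>0$ such that
\[
\|f\|_{L^2(O')}\le C|\log\delta|^{-\sigma}
\]
whenever $\|f\|_{H^s(O_p)}\le1$ and $\|If\|_{L^2(\M_{O_p})}\le\delta\le1/3$.
\end{Theorem}

No analyticity is assumed. The logarithm cannot be avoided, even in the Euclidean plane. There the lines in $\M_{O_p}$ are nearly parallel to the tangent at $p$, which we take to be the $x$-axis. If $\chi\ne0$ is a Gevrey-$2$ cutoff supported in the interior of $O'$, then $f_k=k^{-s}\chi e^{ikx}$ is bounded in $H^s$, has $L^2$ norm comparable to $k^{-s}$, and satisfies $If_k=O(e^{-c'\sqrt k})$; compare \cite{AB}.

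Call a relatively open $O\subset\overline X$ \emph{convexly foliated} if $\overline X$ is strictly $\E$-convex at the points of $O\cap\p X$, and there are a smooth function $\phi$ near $O$ and $c\in\R$ such that:
\begin{itemize}
\item $\phi<c$ on $O$, and $\{z\in O:\phi(z)\le t\}$ is compact for each $t<c$;
\item at each $q\in O$, $d\phi(q)\neq0$ and $\{\phi\ge\phi(q)\}$ is strictly $\E$-convex.
\end{itemize}
Examples are $O_p$, with $\phi=-\tx$, and the sets $\rho^{-1}([0,T))$ of \cite[Corollary 1.2]{Z}. Layer stripping gives the following global result.

\begin{Corollary}\label{global}
If $\dim\tX=2$, $\deg E\le2$ and $O$ is convexly foliated, then $f\mapsto If|_{\M_O}$ is injective on $L^2(O)$. If $\overline X$ is a compact non-trapping surface with strictly convex boundary, then the geodesic X-ray transform is injective on $L^2(X)$.
\end{Corollary}

The method also handles tensors and attenuations. Let $a$ be a smooth complex $N\times N$ matrix function of degree at most one on $S\tX$, that is, a connection plus a Higgs field. Put $I_af(\g)=\int W(t)f(\g(t),\g'(t))\,dt$, where $W'=Wa(\g,\g')$ and $W(0)=\mathrm{Id}$.

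\begin{Theorem}\label{tensor}
Let $\dim\tX=2$, let $O$ be convexly foliated, and let $f\in C^\infty(SO;\C^N)$ have degree at most $m$. Assume that
\begin{equation}\label{deg}
\deg E\le1,\qquad\text{or}\qquad \deg E\le2\ \text{ and }\ m\le1 .
\end{equation}
If $I_af=0$ on $\M_O$, then $f=(G+a)u$, where $u\in C^\infty(SO;\C^N)$ vanishes over $\p X$ and has degree at most $m-1$ (so $u=0$ if $m=0$). The same holds with $E=0$ and $O=\overline X$ for every compact non-trapping surface with strictly convex boundary.
\end{Theorem}

For $E=0$ and $a=0$ this is solenoidal injectivity on symmetric tensors of every order. Finally, the hypothesis on $E$ in Theorem \ref{main} cannot be dropped, so the theorem of \cite{Z} is false as stated when $n=2$.

\begin{Theorem}\label{counter}
Let $X=\{|z-i|<1\}$ in the Euclidean plane and $p=0$. There are a smooth $E$ vanishing to infinite order over $p$, a function $f\in C^\infty(\R^2)$ with $p\in\supp f\subset\overline X$, and a neighborhood $O$ of $p$ in $\overline X$, such that $If=0$ on $\M_O$. The flow is reversible, $\overline X$ is strictly $\E$-convex at $p$, and $E$ can be taken arbitrarily small in $C^\infty$.
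\end{Theorem}

We do not decide the case of finite $\deg E\ge3$, nor the best value of $\sigma$.

The theorem of \cite{UV} has been extended to tensors \cite{SUV} and to matrix weights \cite{PSUZ}, always for $n\ge3$. On simple surfaces the problem with full data was solved in \cite{Mu} for functions, in \cite{PSU} for tensors, and in \cite{SU,PS} with attenuations. Local uniqueness on surfaces was known for straight lines \cite{St}, with certain weights \cite{Bo1,AB}, and for real-analytic metrics \cite{Kr,MST}. Injectivity on non-trapping manifolds with strictly convex boundary was conjectured in \cite{PSU}. On surfaces it was proved for piecewise constant functions \cite{ILS} and for real-analytic metrics \cite{MST}. The smooth local and global questions are listed as open in \cite{Sa}, and the global one again in \cite[Q2]{JR}. Theorem \ref{counter} adapts Boman's examples \cite{Bo0,Bo2}: he corrects a small oscillatory integral by changing the weight, whereas we keep the weight and bend the curve.

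Some singularities are invisible in the two-dimensional local problem, so the elliptic method of \cite{UV,Z} is unavailable. We use first integrals that extend holomorphically in the direction variable. Holomorphic solutions of transport equations were developed in \cite{PU,SU,PSU}. The first integrals are the holomorphic functions on the transport twistor space of Bohr and Paternain \cite{BP1}, which is defined for $\deg E\le2$ in \cite{BP2}. For geodesic flows, Bohr, Monard and Paternain \cite{BMP} constructed local ones close to the Euclidean pair $(z-\mu^2\bar z,\mu)$. Lemma \ref{solve} is a variant of these results. We prove it directly because we need solutions that vanish on a prescribed fibre.

The new step concerns a first integral $Z_w$ vanishing over a point $w$ near $p$. Convexity forces $Z_w$ to omit a sector over the set where we cut off. Analytic continuation along that sector then allows us to use $\log Z_w$ as a test function. This is in the spirit of Hartogs extension and of the moment argument in \cite{St}.

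\section{Proof of the main theorem}

We first work on $D=\{|z|<1\}$, with $z=x+iy$ and $\mu=e^{i\theta}\in\S^1$, and return to the surface later by a dilation. Write $u=\sum_ku_k(z)\mu^k$, and say that $u$ has \emph{modes} in a set of integers if all other $u_k$ vanish. Let $\H$ be the space of $C^2$ functions on $\overline D\times\{|\mu|\le1\}$ that are holomorphic in $\mu$. Put
\[
L=\mu\p_z+\bar\mu\p_{\bar z}+\kappa\p_\theta,\qquad P=L+a .
\]
Here $\kappa$ is real with modes in $[-2,2]$, and $a$ is an $N\times N$ matrix with modes in $[-1,2]$. Both are smooth on $\{|z|\le6\}\times\S^1$, with $C^{12}$ norms at most $\e$, and $\e$ is small depending only on $N$. Since $\p_\theta$ kills the mode zero,
\begin{equation}\label{modes}
u\text{ has modes}\ge0\quad\Longrightarrow\quad Pu\text{ has modes}\ge-1 .
\end{equation}

Let $(z_t,\theta_t)$ be the orbit of $L$ through $(z,\theta)\in\overline D\times\S^1$, and let $\mu_t=e^{i\theta_t}$. For $|w|\le1$ and $|t|\le4$, the function $|z_t-w|^2$ is strictly convex in $t$. In particular, an orbit segment of this kind with ends in $D$ stays in $D$. Since $(z_t-z)/t=\int_0^1\mu_{st}\,ds$, for each sign the change of variables
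\begin{equation}\label{polar}
(t,\theta)\mapsto(r,\alpha),\qquad z_{\pm t}-z=\pm re^{i\alpha},\qquad 0\le t\le4,
\end{equation}
is within $O(\e)$ of the identity in $C^{10}$, derivatives in $z$ included. At $t=0$ it equals the identity and has Jacobian one.

\begin{Lemma}\label{solve}
Let $w\in D$, and let $F\in C^\infty(\overline D\times\S^1;\C^N)$ have modes $\ge-1$. There is $h\in\H$ with
\[
Ph=F,\qquad h(w,\cdot)=0,\qquad \|h\|_{C^2}\le C\|F\|_{C^7},
\]
where $C$ depends only on $N$.
\end{Lemma}

\begin{proof}
Extend functions of $z$ from $\overline D$ to functions supported in $|z|\le2$, by a fixed linear operator bounded on all $C^l$ and $H^l$. We omit it from the notation. With $W'=Wa(z_t,\theta_t)$ and $W(0)=\mathrm{Id}$, set
\[
TF(z,\theta)=-\frac12\int_{-4}^4\operatorname{sgn}(t)W(t)F(z_t,\theta_t)\,dt .
\]
Then $PTF=F$ over $\overline D$. Let $\tau(z,\theta)$ be the time at which the orbit is closest to $w$. It is the unique, nondegenerate, zero of $\operatorname{Re}(\bar\mu_t(z_t-w))$. For a function $q$ on $\S^1$, the function $Sq=W(\tau)q(\theta_\tau)$ solves $PSq=0$ and equals $q$ over $w$. Hence
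\[
u=T_wF:=TF-S\big(TF(w,\cdot)\big)
\]
satisfies $Pu=F$, $u(w,\cdot)=0$ and $\|u\|_{C^l}\le C\|F\|_{C^l}$ for $l\le7$.

Split $u=u^++u^-$ into modes $\ge0$ and $\le-1$, and put $BF=Pu^-$, so that
\begin{equation}\label{plus}
Pu^+=F-BF .
\end{equation}
By \eqref{modes} and \eqref{plus}, $BF$ has modes $\ge-1$. Since $P$ raises modes by at most two, $BF$ also has modes $\le1$. Thus
\begin{equation}\label{B}
BF=\bar\mu\,\p_zu_{-2}+\p_zu_{-1}+B'u,
\end{equation}
where $B'u$ is a combination of $u_{-1},u_{-2},u_{-3}$, undifferentiated, with coefficients $O(\e)$.

Let $\F$ be the space of $F=F_{-1}\bar\mu+F_0+F_1\mu$ with $F_j\in H^6(D)\subset C^4(\overline D)$. We claim that $\mathrm{Id}-B$ is invertible on $\F$, uniformly in $w$.

First let $\kappa=0$ and $a=0$. Then $Sq$ is independent of $z$ and does not contribute to \eqref{B}. In polar coordinates, the mode $k$ of $T(f\mu^j)$ is zero if $j-k$ is even. If $j-k$ is odd, it is the convolution of $f$ with
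\[
\frac{1}{2\pi|\zeta|}\Big(\frac{\zeta}{|\zeta|}\Big)^{j-k}.
\]
For $j-k=1$ this kernel is $1/(2\pi\bar\zeta)$, and $\p_\zeta(\pi\bar\zeta)^{-1}$ is the Dirac mass. Therefore
\[
(\mathrm{Id}-B)(F_{-1},F_0,F_1)=\big(\tfrac12F_{-1}-RF_1,\ \tfrac12F_0,\ F_1\big),
\]
where $R$ comes from a Fourier multiplier homogeneous of degree zero and is bounded on $H^6$. This triangular operator is invertible.

In general, \eqref{polar} shows that the mode $k$ of $T(f\mu^j)$ is
\[
\iint b(z,r,\alpha)f(z+re^{i\alpha})\,dr\,d\alpha .
\]
Here $b$ differs from its flat counterpart $b^0$ by $O(\e)$ in $C^9$, and $b=b^0$ at $r=0$. So $b-b^0=rb'$, and the difference of the two operators is
\[
\int b'(z,|\zeta|,\arg\zeta)f(z+\zeta)\,dA(\zeta).
\]
This kernel and its $z$-derivatives up to order seven are $O(\e)$, with $\zeta$-gradients $O(\e/|\zeta|)$, which is locally integrable. Moving one derivative from $f$ to the kernel, we see that the difference maps $H^6$ to $H^7(D)$ with norm $O(\e)$.

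For the term $Sq$, use $\theta_\tau=\theta+O(\e)$ as the variable of integration in its Fourier coefficients. Then no derivative falls on $q$, and
\[
\|(Sq)_k-q_k\|_{H^7(D)}\le C\e\|q\|_{C^0},\qquad -3\le k\le-1 .
\]
Also $\|TF(w,\cdot)\|_{C^0}\le C\|F\|_\F$. By \eqref{B}, the operator $B$ on $\F$ is within $O(\e)$ of its flat counterpart. This proves the claim.

For $F$ as in the lemma, \eqref{B} gives $\|BF\|_\F\le C\|F\|_{C^7}$. Solve $F'-BF'=BF$ in $\F$ and put $h=(T_w(F+F'))^+$. Then $h(w,\cdot)=0$, and $Ph=F$ by \eqref{plus}. Finally $T_w(F+F')$ is $C^4$, so the power series in $\mu$ defining $h$ converges in $C^2$, with the stated bound.
\end{proof}

The orbits through $z=0$, $\mu=\pm1$ project to graphs $y=y_\pm(x)$ over $|x|\le1$. Fix a compact set
\begin{equation}\label{A}
A\subset\{z\in D:\ y>\max(y_+(x),y_-(x))\}.
\end{equation}
From now on, $\log$ of a complex number denotes the branch with imaginary part in $(-\pi/2,3\pi/2)$, and $\Log$ denotes the principal branch. Put
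\[
\Sigma_\eta=\{\zeta\ne0:\ |\arg\zeta+\pi/2|\le\eta\}.
\]

\begin{Lemma}\label{sector}
For each $w\in D$ there are a scalar $Z_w\in\H$, with $LZ_w=0$ and $|Z_w|\le5$, and $\Lambda_w\in L^2(D\times\S^1)$, with modes $\ge0$, such that:
\begin{enumerate}
\item[(a)] Off the orbits through $w$, $\Lambda_w$ is $C^1$ and $L\Lambda_w=\bar\mu/(\bar z-\bar w)$. The $L^2$ norms of $\Lambda_w$ and $|Z_w|^{-1/4}$ are bounded uniformly in $w$.
\item[(b)] There is $\eta>0$, depending on $A$, such that for $|w|<\eta$ the function $Z_w$ omits $\Sigma_\eta$ on $A\times\S^1$, and
\[
\Lambda_w=\overline{\log(z-w)}+\log Z_w\quad\text{almost everywhere on }A\times\S^1 .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $Z^0=(z-w)-\mu^2(\bar z-\bar w)$. The functions $LZ^0=-2i\kappa\mu^2(\bar z-\bar w)$ and $L\mu=i\kappa\mu$ are $O(\e)$ and have modes $\ge-1$. Lemma \ref{solve}, with $a=0$, gives first integrals $\tilde Z=Z^0+O(\e)$ and $M=\mu+O(\e)$ in $\H$, with $\tilde Z(w,\mu)=0$ and $M(w,\mu)=\mu$. Put
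\[
Z_w=(b_0+b_1M)\tilde Z,\qquad\text{where }\ b_0\pm b_1=1/\p_z\tilde Z(w,\pm1).
\]
Then $LZ_w=0$, $Z_w(w,\cdot)=0$ and $\|Z_w-Z^0\|_{C^2}=O(\e)$. The function $c(\mu)=\p_zZ_w(w,\mu)$ is $1+O(\e)$ in $C^1$, and $c(\pm1)=1$.

(a) Let $z-w=re^{i\alpha}\ne0$. As a function of $\mu$ in the closed disc,
\[
Q=Z_w/(z-w)=1-e^{-2i\alpha}\mu^2+O(\e)\quad\text{in }C^1 .
\]
By \eqref{polar} there is one orbit from $w$ to $z$ and one from $z$ to $w$. Their directions $\mu_\pm=\pm e^{i\alpha}+O(\e)$ at $z$ depend continuously on $z$. Since $Z_w$ is constant on orbits, $Q(\mu_\pm)=0$.

Put $Q_0=(1-\bar\mu_+\mu)(1-\bar\mu_-\mu)$. Then $Q-Q_0$ is $O(\e)$ in $C^1$ and vanishes at $\mu_\pm$. Hence
\[
|Q-Q_0|\le C\e\min_\pm|\mu-\mu_\pm|\le C\e|Q_0| .
\]
Define
\[
\Lambda_w=2\log r+\Log(1-\bar\mu_+\mu)+\Log(1-\bar\mu_-\mu)+\Log(Q/Q_0).
\]
For each $z\neq w$ this belongs to the Hardy space in $\mu$. Off the orbits through $w$ it is a continuous logarithm of the nonvanishing $C^2$ function $(\bar z-\bar w)Z_w$. This gives the formula for $L\Lambda_w$. The $L^2$ bounds follow because $|Z_w|$ is comparable to $r|\mu-\mu_+||\mu-\mu_-|$.

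(b) At $z=w$ the equation $LZ_w=0$ gives $\p_{\bar z}Z_w=-\mu^2c(\mu)$. By Taylor's formula,
\begin{equation}\label{taylor}
Z_w(w+is\mu,\mu)=2is\mu\,c(\mu)+O(\e s^2),\qquad s\in\R,\ |\mu|=1 .
\end{equation}
Let $|w|<\eta$, and suppose that $Z_w\in\Sigma_\eta$ at some point over $z\in A$. Follow the orbit of this point until it is closest to $w$. If $\eta$ is small it remains over $D$, and it arrives at a point $(w+is\mu,\mu)$ with $0<|s|\le2$.

Write $s\mu=-|s|e^{i\beta}$ with $|\beta|\le\pi$, so that $\mu=\pm e^{i\beta}$. By \eqref{taylor},
\[
\beta+\arg c(\pm e^{i\beta})=O(\eta+\e|s|)\pmod{2\pi}.
\]
Since $c(\pm1)=1$, we have $|\arg c(\pm e^{i\beta})|\le C\e|\beta|$. Therefore $|\beta|\le C(\eta+\e|s|)$.

The orbit is thus a graph $y=Y(x)$ passing through $w-i|s|e^{i\beta}$ with slope $\tan\beta$. The function $Y$ solves the same second order equation as $y_\pm$, with the sign as above, and the right side of this equation is $O(\e)$ in $C^1$. So $d=Y-y_\pm$ satisfies $|d''|\le C\e(|d|+|d'|)$. At $x_0=\operatorname{Re}w+|s|\sin\beta$,
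\[
d(x_0)=-|s|+O(\eta+\e|s|),\qquad d'(x_0)=O(\eta+\e|s|).
\]
Gronwall's inequality gives
\[
d(x)\le-|s|+C(\eta+\e|s|)\le C\eta\qquad\text{for }|x|\le1 .
\]
The graph meets $A$, so this contradicts \eqref{A} when $\eta$ is small.

It remains to compare branches. For $z\in A$ and small $\eta$ we can take $\alpha\in[-\pi/4,5\pi/4]$. On each of the two arcs of $\S^1\setminus\{\mu_\pm\}$, the function $\operatorname{Im}\Lambda_w+\alpha$ is a continuous argument of $Z_w$. It never equals $-\pi/2$ modulo $2\pi$. At the points $\mu=\pm ie^{i\alpha}$, one on each arc, it equals $\alpha+O(\e)$. So it stays in $(-\pi/2,3\pi/2)$, which proves the formula.
\end{proof}

The next proposition is the heart of the proof. Unmarked norms are those of $L^2(D\times\S^1;\C^N)$.

\begin{Proposition}\label{key}
Let $a$ have modes in $[-1,1]$, and let $A$ satisfy \eqref{A}. There are a disc $V$ centered at $0$ and $\sigma>0$ with the following property. Suppose $u\in L^2$ has compact support in $D\times\S^1$ and
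\[
Pu=F+\nu_0+\nu_1,
\]
where $F\in L^2$ has modes $\ge-1$, $\nu_0$ is supported over $A$, and
\[
\|u\|+\|\nu_0\|\le1,\qquad \|\nu_1\|\le\delta\le1/3 .
\]
Then for all $k\le-1$ and $\varphi\in C_c^\infty(V)$,
\begin{equation}\label{est}
\Big|\int u_k\varphi\,dA\Big|\le C_k\|\varphi\|_{C^1}|\log\delta|^{-\sigma}.
\end{equation}
In particular, if $\nu_1=0$, then $u$ has modes $\ge0$ over $V$.
\end{Proposition}

\begin{proof}
Take $\eta<1$ from Lemma \ref{sector} and $V=\{|w|<\eta\}$. Let $\psi\in\H$ be a row vector solving
\begin{equation}\label{adj}
L\psi+(2i\kappa+\p_\theta\kappa)\psi-\psi a=0 .
\end{equation}
The constants below depend on an upper bound for $\|\psi\|_{C^1}$. The divergence of $L$ with respect to $dA\,d\theta$ is $\p_\theta\kappa$, so \eqref{adj} gives
\[
\operatorname{div}(\mu^2\psi u\,L)=\mu^2\psi\,Pu .
\]
Let $\Lambda\in L^2$ have modes $\ge0$ and be $C^1$ along almost every orbit, with $uL\Lambda\in L^1$. In flow box coordinates we may integrate by parts along almost every orbit and then apply Fubini's theorem. The term $\mu^2\psi F\Lambda$ has modes $\ge1$ and integrates to zero. We obtain
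\begin{equation}\label{parts}
\iint\mu^2\psi(\nu_0+\nu_1)\Lambda\,dA\,d\theta=-\iint\mu^2\psi u\,L\Lambda\,dA\,d\theta .
\end{equation}

Fix $w\in V$, and for $\zeta\in\Sigma_{\eta/2}\cup\{0\}$ with $|\zeta|\le10$ define
\[
\Phi(\zeta)=\iint_{A\times\S^1}\mu^2\psi\,\nu_0\log(Z_w-\zeta)\,dA\,d\theta .
\]
By Lemma \ref{sector}(b), on $A\times\S^1$ the number $Z_w-\zeta$ avoids $-i(0,\infty)$, and $|Z_w-\zeta|\ge c_\eta(|Z_w|+|\zeta|)$. So $\Phi$ is continuous, bounded uniformly in $w$, and holomorphic inside the sector.

If $|\zeta|=10$, then $Z_w-\zeta$ lies in the upper half plane on all of $\overline D\times\{|\mu|\le1\}$. Thus $\log(Z_w-\zeta)$ is a first integral in $\H$, and \eqref{parts} gives $|\Phi(\zeta)|\le C\delta$. The harmonic function
\[
(|\zeta|/10)^{\pi/\eta}\cos\big(\tfrac\pi\eta(\arg\zeta+\tfrac\pi2)\big)
\]
vanishes on the sides of the sector and is at most one on the arc. The maximum principle for $\log|\Phi|$ yields
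\[
|\Phi(-it)|\le C\delta^{(t/10)^{\pi/\eta}},\qquad 0<t\le10 .
\]
On the other hand, on $A\times\S^1$,
\[
|\log(Z_w+it)-\log Z_w|\le C\int_0^t\frac{ds}{|Z_w|+s}\le Ct^{1/4}|Z_w|^{-1/4},
\]
so $|\Phi(-it)-\Phi(0)|\le Ct^{1/4}$. Choosing $t=10|\log\delta|^{-\eta/2\pi}$, we get
\begin{equation}\label{Phi}
|\Phi(0)|\le C\delta_1,\qquad \delta_1:=|\log\delta|^{-\eta/8\pi}.
\end{equation}

Put $m_\psi(z)=\int\mu\psi u\,d\theta$. For almost every $w\in V$ the function $u/(z-w)$ is integrable, so we may take $\Lambda=\Lambda_w$ in \eqref{parts}. By Lemma \ref{sector} and \eqref{Phi},
\[
\int\frac{m_\psi(z)}{\bar z-\bar w}\,dA(z)
=-\iint_{A\times\S^1}\mu^2\psi\,\nu_0\,\overline{\log(z-w)}\,dA\,d\theta+O(\delta_1).
\]
The integral on the right is antiholomorphic in $w\in V$. Integrating the identity against $\p_w\varphi$ therefore gives
\begin{equation}\label{mpsi}
\Big|\int m_\psi\varphi\,dA\Big|\le C\delta_1\|\nabla\varphi\|_{L^1},\qquad\varphi\in C^\infty_c(V).
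\end{equation}

We now choose $\psi$. The mode $-2$ of $2i\kappa+\p_\theta\kappa$ vanishes. Hence the transpose of \eqref{adj} has a zeroth order term of size $O(\e)$ with modes in $[-1,2]$, and Lemma \ref{solve} applies to it. Fix $k\le-1$ and a unit row vector $e$. Correcting $\mu^{-k-1}e$ by that lemma, we obtain for each $w'\in D$ a solution of \eqref{adj} with
\[
\psi(w',\mu)=\mu^{-k-1}e,\qquad \|\psi\|_{C^1}\le C_k .
\]
For this solution,
\[
|m_\psi(z)-2\pi e\,u_k(z)|\le C_k|z-w'|\int|u(z,\theta)|\,d\theta .
\]
Split $\varphi$ by a partition of unity subordinate to discs of radius $r\le1$ with bounded overlap. Apply \eqref{mpsi} to each piece, with $w'$ a point in its support. Summing, we find
\[
\Big|\int e\,u_k\varphi\,dA\Big|\le C_k\|\varphi\|_{C^1}(r^{-1}\delta_1+r).
\]
The choice $r=\delta_1^{1/2}$ proves \eqref{est}. If $\nu_1=0$, let $\delta\to0$.
\end{proof}

We return to the surface. Let $K=\{\phi\ge\phi(q)\}$ be strictly $\E$-convex at $q$. Take isothermal coordinates centered at $q$, with $g=e^{2\omega}|dz|^2$ and $d\phi(q)$ a positive multiple of $dy$. Writing unit vectors as $e^{-\omega}\mu$, we have
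\[
e^\omega G=L,\qquad\kappa=e^\omega\lambda+\omega_y\cos\theta-\omega_x\sin\theta .
\]
So $\kappa$ has degree at most $\max(\deg E,1)$.

Replacing $z$ by $rz$ turns $\kappa$ into $r\kappa(rz,\theta)$, and acts in the same way on $e^\omega a$. For small $r$ the smallness assumptions above therefore hold. By strict convexity, $K\cap\overline D\setminus\{0\}$ then lies strictly above both graphs $y_\pm$. Fix a real $\chi\in C_c^\infty(D)$ equal to one near $0$. The set
\[
A=K\cap\supp d\chi
\]
satisfies \eqref{A}, and we may assume $\chi=1$ on $V$.

\begin{Proposition}\label{uc}
Assume \eqref{deg}, and let $a$ have degree at most one. Let $u$ be an $L^2$ function on the unit circle bundle over a neighborhood of $q$, vanishing over the complement of $K$. If $f=(G+a)u$ is in $L^2$ and has degree at most $m$, then $u$ has degree at most $m-1$ near $q$. For $m=0$ this means that $u=0$ near $q$.
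\end{Proposition}

\begin{proof}
Let $l=\max(m-1,0)$ and $P=L+e^\omega a-il\kappa$. By \eqref{deg}, the zeroth order term has modes in $[-1,1]$, and it is small after the dilation. We have
\[
P(\chi\mu^lu)=\chi\mu^le^\omega f+(L\chi)\mu^lu .
\]
The first term has modes $\ge-1$, and the second is supported over $A$. By Proposition \ref{key}, $u$ has modes $\ge-l$ near $q$. The same argument for $\bar u$ shows that $u$ has modes $\le l$.

If $m=0$, then $u=u(z)$ near $q$. The modes $\pm1$ of the equation read $du+\alpha u=0$, with $\alpha$ a smooth matrix of one-forms. So $u$ is smooth and solves a linear homogeneous ordinary differential equation along every curve. Since it vanishes outside $K$, it vanishes near $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove injectivity for any convexly foliated $O$. Over $\{\phi\le t\}\cap O$, compactness gives $b>0$ such that $G^2\phi\le-b$ wherever $|G\phi|\le b$. Thus from each point of $SO$, in at least one time direction, $\phi$ decreases along the orbit until the orbit reaches $\p X$. The time needed is locally bounded. An orbit coming from the interior meets $\p X$ transversally, by strict convexity.

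If the backward orbit of $(z,v)$ reaches $\p X$ within $O$, at time $-\tau_-$, use the first of the formulas
\begin{equation}\label{u}
u(z,v)=\int_{-\tau_-}^0f(\g(t))\,dt,\qquad u(z,v)=-\int_0^{\tau_+}f(\g(t))\,dt .
\end{equation}
Otherwise the forward orbit does so, at time $\tau_+$, and we use the second. In either case $Gu=f$.

Suppose $If=0$ on $\M_O$. Then the formulas agree whenever both make sense. So $u$ is locally in $L^2$ and vanishes where orbits cross $\p X$. Extending $u$ and $f$ by zero outside $\overline X$, we have $Gu=f$ near every point of $O$.

If $u\ne0$, then $\phi$ attains its minimum on the projection of $\supp u$ to $O$, at some point $q$. Near $q$, the function $u$ vanishes over $\{\phi<\phi(q)\}$. Proposition \ref{uc} gives $u=0$ near $q$, a contradiction. Hence $u=0$ and $f=0$.

For stability, take $O=O_p$, in which the orbit segments have bounded length, and define $u$ by \eqref{u}. Use the coordinates above with $q=p$ and $K=\overline X$. Make the dilation so strong that $\overline D\cap\overline X\subset O_p$ and that $G^2\rho<0$ wherever $G\rho=0$ over $\overline D$. Then each orbit segment in $D$ meets $\overline X$ in an interval, possibly empty.

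Extend $u$ over $D\setminus\overline X$ as follows. It is zero on orbits that miss $\overline X$, and zero before an orbit enters $\overline X$. After an orbit leaves $\overline X$, it keeps its exit value. That value is $If(\g)$ if the segment $\g$ just traversed belongs to $\M_{O_p}$, and zero otherwise. With $f$ extended by zero, $Gu=f$ over $D$. Moreover $\|u\|\le C$, and the $L^2$ norm of $u$ over $D\setminus\overline X$ is at most $C\delta$. Now
\[
L(\chi u)=\chi e^\omega f+(L\chi)u\,1_{\overline X}+(L\chi)u\,1_{D\setminus\overline X}.
\]
After division by a constant, Proposition \ref{key} applies to $\chi u$ and to $\chi\bar u$. So \eqref{est} holds for $k=\pm1,\pm2$. Over $V$, the mode zero of the equation is
\[
e^\omega f=\p_zu_{-1}+\p_{\bar z}u_1+\sum_{1\le|k|\le2}ik\,\kappa_{-k}u_k .
\]
Hence $|\int f\varphi\,dA|\le C\|\varphi\|_{C^2}|\log\delta|^{-\sigma}$ for $\varphi\in C_c^\infty(V)$. If $\chi_1\in C_c^\infty(V)$ equals one near $0$, it follows that
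\[
\|\chi_1f\|_{H^{-4}}\le C|\log\delta|^{-\sigma}.
\]
We may assume $s<1/2$. Then extension by zero is bounded on $H^s$, so $\|\chi_1f\|_{H^s}\le C$. Interpolation gives the estimate of the theorem, with exponent $\sigma s/(s+4)$.
\end{proof}

\section{Proof of the global results}

We use the following theorem of Betel\'u, Gulliver and Littman \cite{BGL}, in the form stated in \cite[Lemmas 2.1 and 2.2]{PSUZ}. A compact connected non-trapping surface with strictly convex boundary carries a smooth function $\phi_0$ with positive definite Hessian. This function has a unique minimum point $z_0$ and no critical point other than possibly $z_0$. Consequently $\overline X\setminus\{z_0\}$ is convexly foliated for $E=0$, with $\phi=-\phi_0$.

\begin{proof}[Proof of Corollary \ref{global}]
The first assertion was established in the proof of Theorem \ref{main}. For the second, apply it to $O=\overline X\setminus\{z_0\}$ in each component.
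\end{proof}

\begin{proof}[Proof of Theorem \ref{tensor}]
Define $u$ by \eqref{u}, with integrand $W(t)f(\g(t),\g'(t))$. Since $I_af=0$, the two formulas agree where both apply. So $(G+a)u=f$, $u$ vanishes over $\p X$, and $u$ is smooth except possibly at vectors tangent to $\p X$.

Apply Proposition \ref{uc} to the extension of $u$ by zero, with $K=\overline X$. It shows that $u$ has degree at most $m-1$ near each point of $O\cap\p X$. For $m\geq1$, such a function is determined linearly by its values in $2m-1$ directions, which we can choose transversal to $\p X$. Hence $u$ is smooth on $SO$.

Let $u'$ be the sum of the modes of $u$ with $|k|\ge m$. It is smooth and vanishes near $\p X$. By \eqref{deg}, $(G+a)(u-u')$ has degree at most $m$, and therefore so does $(G+a)u'$. If $u'\ne0$, apply Proposition \ref{uc} to $u'$ at a point $q$ where $\phi$ is minimal on the projection of $\supp u'$. Near $q$ the function $u'$ has degree at most $m-1$, so it vanishes there. This is a contradiction, and thus $u'=0$.

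On a non-trapping surface, $u$ is defined on all of $S\overline X$, and it is smooth by the same argument. We get $u'=0$ off $z_0$, and then everywhere by continuity.
\end{proof}

\section{Proof of the counterexample}

We prove Theorem \ref{counter}. Choose real $\alpha\in C_c^\infty((1,2))$ with $\alpha=1$ on $[5/4,7/4]$, and real $\beta\in C_c^\infty((1,8))$ with $\beta(t)=t$ on $[2,6]$. Put
\[
f(x,y)=\sum_{k\ge6}2^{-k^2}\alpha(2^kx)\beta(2^ky)\cos(4^kx).
\]
The terms have disjoint supports in $X$, the sum is smooth, and $0\in\supp f$. Consider the lines $y=\eta+\xi x$ with $|\xi|\le1/4$. Since $f\ne0$ implies $y>x/2>0$, the function $f$ vanishes on these lines when $\eta\le0$. We shall bend the lines with small $\eta>0$.

Call a smooth function of $\eta>0$ and other variables \emph{tempered} if each derivative, including the function itself, is bounded by some power of $1/\eta$. Call it \emph{flat} if each derivative is $O(\eta^j)$ for all $j$. The strip $|y-\eta-\xi x|\le\eta/10$ meets only the terms of $f$ with $1/3\le2^k\eta\le10$. So on this strip
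\[
F=2^{(\log_2\eta)^2}f
\]
is tempered and is supported where $x$ is comparable to $\eta$. Define
\[
\varphi(x;\xi,\eta)=(F_y-\xi F_x)\big|_{y=\eta+\xi x},\qquad Y=\eta+\xi x+t\varphi,
\]
\[
J(\xi,\eta,t)=\int F(x,Y)\sqrt{1+Y_x^2}\,dx .
\]
For $|t|\le\eta^{C_1}$, with $C_1$ large, the graph of $Y$ lies in the strip and $J$ is tempered.

The function $J(\xi,\eta,0)$ is flat. Indeed, each integration by parts against $\cos(4^kx)$ gains a factor $2^{-k}$, comparable to $\eta$, while a derivative in $(\xi,\eta)$ costs only a fixed power of $\eta$. One integration by parts also gives
\[
\p_tJ(\xi,\eta,0)=(1+\xi^2)^{-1/2}\int\varphi^2\,dx .
\]

To bound this from below, choose $k$ with $5/2\le2^k\eta\le5$. Then choose $x$ with $2^kx\in[5/4,7/4]$ and $4^kx\in\pi\mathbb Z$. At this point of the line, $f_x=0$ and $|f_y|=2^{k-k^2}$, so $|\varphi|\ge\eta^{C_2}$. Since $\varphi_x$ and $\p_t^2J$ are tempered, there are $C_3,C_4$ such that
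\[
\p_tJ\ge\eta^{C_3}\qquad\text{for }|t|\le\eta^{C_4}\text{ and small }\eta .
\]

Hence, for small $\eta$, the equation $J=0$ has a unique solution $t=t(\xi,\eta)$ in this interval. Implicit differentiation shows that it is tempered. It is in fact flat, because
\[
t=-J(\xi,\eta,0)\Big/\int_0^1\p_tJ(\xi,\eta,st)\,ds
\]
and the reciprocal of the denominator is tempered.

Set $Y(x;\xi,\eta)=\eta+\xi x+t(\xi,\eta)\varphi$ for small $\eta>0$, and $Y=\eta+\xi x$ for $\eta\le0$. This function is smooth and agrees with $\eta+\xi x$ to infinite order at $\eta=0$. The function $f$ integrates to zero over each of its graphs with respect to arclength.

The map $(x,\xi,\eta)\mapsto(x,Y,\arctan Y_x)$ is a diffeomorphism near the origin. So the curvature $Y_{xx}(1+Y_x^2)^{-3/2}$ is a smooth function $\lambda(z,\theta)$ near $z=0$, $\theta=0$. It vanishes to infinite order at $z=0$, since these points correspond to $\eta=0$. Multiply $\lambda$ by a cutoff equal to one near $(0,0)$, extend it by $\lambda(z,\theta+\pi)=-\lambda(z,\theta)$, and put $E=\lambda v^\perp$. The flow is reversible, and $\overline X$ is strictly $\E$-convex at $0$. Shrinking the cutoff in $z$ makes $E$ as small as we wish in $C^\infty$.

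Let $O$ be a sufficiently small neighborhood of $0$ in $\overline X$. A curve in $\M_O$ is tangent somewhere to a level set of $\rho$, so it is short and nearly horizontal. It is therefore part of a graph $y=Y(x;\xi,\eta)$ with $(\xi,\eta)$ small, traversed in one of the two directions. By strict convexity, that graph meets $\overline X$ near $0$ in a single arc, and this arc contains all points of the graph at which $f\ne0$. Thus $If=0$ on $\M_O$. \qed

\end{document}
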